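\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\sv}{\mathsf v}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{Einstein's relation and the Euler limit for one-dimensional driven lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-dimensional lattice gases with finite range interactions that are driven by a constant field. By solving a tilted stationary equation perturbatively we prove Einstein's relation for the stationary current: the conductivity is given by the Green--Kubo formula when the volume is sent to infinity first and the field to zero afterwards. No gradient condition, no monotonicity and no knowledge of the driven steady state are needed. The same equation determines the large scale dynamics at a fixed field, provided that the Gibbs measures are stationary and the flux is concave or convex. In this case we prove convergence to the entropy solution of the conservation law for all times, shocks included, without assuming attractiveness.
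\end{abstract}

\section{Introduction}

The driven lattice gas is a basic model of transport away from equilibrium. It was proposed in~\cite{KLS} as a description of fast ionic conductors, and its one-dimensional versions are also used for traffic flow and interface growth. The general theory is presented in~\cite{KL,Spohn}.

Our aim is to determine the current carried by such a gas on large scales. A configuration is an element $\eta$ of $\{0,1\}^{\Z}$, and the dynamics has the generator
\begin{equation}\label{e:gen}
\cL f=\sum_x c_x\nabla_x f,\qquad \nabla_xf(\eta)=f(\eta^x)-f(\eta).
\end{equation}
Here $\eta^x$ is $\eta$ with the occupations of $x$ and $x+1$ exchanged. The rates $c_x(\eta)$ are strictly positive, translation covariant and of finite range. The exchange carries $s_x=\eta_x-\eta_{x+1}$ particles to the right. A field $E$ is applied by setting $c_x=c_x^0e^{Es_x/2}$, where $c^0$ satisfies detailed balance for a finite range Hamiltonian $H$. The temperature is arbitrary and is included in $H$.

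We are interested in two quantities. The first is the stationary current $j_N$ on a ring of $N$ sites, with density tending to $\rho$. Linear response theory predicts Einstein's relation
\begin{equation}\label{e:einstein}
\lim_{E\to0}\ \lim_{N\to\infty}\frac{j_N}{E}=\sigma(\rho)=\chi(\rho)D(\rho),
\end{equation}
where $\sigma$ is the Green--Kubo conductivity, $\chi$ the compressibility and $D$ the bulk diffusion coefficient~\cite{KLS,Spohn}. The second is the density on the Euler scale, where space and time are rescaled by the same factor. It is expected to be the entropy solution of
\begin{equation}\label{e:euler}
\partial_t\rho+\partial_xG(\rho)=0,
\end{equation}
with $G$ the steady state current.

On a fixed ring the response to $E$ follows from finite-dimensional perturbation theory. Fields of order $1/N$ are treated in~\cite{BFG}, using the nongradient method of~\cite{VY}. For the order of limits in~\eqref{e:einstein} the steady state is unknown, unless the rates satisfy a gradient condition, and we know of no earlier proof for nongradient rates. The interchange of limits is a real issue: with two conserved densities, an arbitrarily weak drive can cause phase separation and destroy the current~\cite{EKKM}. Einstein's relation has been proved when the force acts on a single particle~\cite{GMP,LR,Lou}, recently with a rate of convergence~\cite{BX}.

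Equation~\eqref{e:euler} has been derived for all times for attractive systems, that is, systems whose dynamics preserves the order of configurations~\cite{BGRS,Rez,Sep}. Without attractiveness, the relative entropy method~\cite{Yau} applies as long as the solution is smooth. Compensated compactness reaches beyond shocks~\cite{Fritz,FT}, but it requires an added symmetric dynamics whose strength diverges with the scale. To our knowledge, the passage through shocks for nonattractive gases with fixed rates has remained open.

We settle the first problem in one dimension, and the second for concave or convex flux. The precise statements are Propositions~\ref{p:weak} and~\ref{p:euler}. Informally, they read as follows.

\begin{prop}
(i) For every $H$ and $c^0$, and uniformly in $\rho$,
\[
\lim_{E\to0}\ \limsup_{N\to\infty}\big|j_N/E-\sigma(\rho)\big|=0 .
\]
(ii) Suppose that the Gibbs measures of $H$ are stationary for~\eqref{e:gen} and that $G$ is concave or convex. Then, for arbitrary initial profiles and all times, the density converges on the Euler scale to the entropy solution of~\eqref{e:euler}.
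\end{prop}

Our weak field argument resembles the treatment of a single Brownian particle in a tilted periodic potential by Latorre, Pavliotis and Kramer~\cite{LPK}. They expand the stationary equation around equilibrium and obtain the transport coefficients from Poisson equations for the unforced generator and their solvability conditions. In their problem the equilibrium state is unique. In ours there is one for each density, so the zeroth order term is an unknown mixture. We therefore tilt the stationary equation by a second small parameter $\theta$. The conditions that appear at first order in $\theta$ restrict the mixture enough to determine the current.

Several ideas are borrowed. We use the logarithmic transformation of viscosity solution theory~\cite{EI}, and a one-sided conditional version of Holley's free energy argument~\cite{Hol}. The structure theorem for closed forms is taken from~\cite{VY}. The test functions of Section~\ref{s:lin} are modelled on Widom's insertion method~\cite{Wid} and are related to the gradient rates of~\cite{Nag}. The last step of Section~\ref{s:euler} is the observation that a single entropy suffices for a convex flux~\cite{DOW,Pan}.

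Section~\ref{s:formulas} reduces both problems to a bound on the eigenvalue of the tilted equation. This bound is proved for weak fields in Section~\ref{s:lin} and for fixed fields in Section~\ref{s:euler}. Conclusions are drawn in Section~\ref{s:concl}. The entropy estimate on which both proofs rest is established in Appendix~\ref{s:app}.

\section{Formulas for the Current and the Conductivity}\label{s:formulas}

We write $\tau_xf(\eta)=f(\eta_{\cdot+x})$, and call $f$ local if it depends on finitely many sites. Let $H=\sum_x\tau_x\Phi$. We fix $R\ge1$ such that $\Phi$ depends only on the sites in $(-R,0]$, and $c_0$ only on those in $[-R,R]$. For an interval $B$, $H_B$ is the sum of the terms of $H$ whose $R$ sites lie in $B$. The bond $x$, which joins $x$ and $x+1$, is \emph{interior} to $B$ if $[x-R,x+R]\subset B$. Put $c_x^*(\eta)=c_x(\eta^x)e^{-\nabla_xH(\eta)}$. We consider two classes of rates:
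\begin{itemize}
\item[(R)] $c_x=c_x^0e^{Es_x/2}$, where $(c^0_x)^*=c^0_x$ and $0<E\le1$;
\item[(G)] $c_0^*-c_0=k-\tau_1k$ for some local function $k$.
\end{itemize}
Condition (G) is the usual condition for the Gibbs measures to be stationary~\cite{KLS,Spohn}.

For each density $r\in(0,1)$ the Gibbs measure $\mu_r$ is a mixing Markov chain. The transfer matrix gives
\begin{equation}\label{e:gibbs}
\mu_r(\eta_B)=\mathsf u\,\sv\,z^{N_B}q^{|B|}e^{-H_B(\eta)},\qquad |B|\ge R .
\end{equation}
Here $N_B$ is the number of particles in $B$, $z=z(r)$ is the fugacity, and $1/q(r)$ is the leading eigenvalue. The positive factors $\mathsf u$ and $\sv$ depend on $r$ and on the first and the last $R$ sites of $B$, respectively. The function $q$ is continuous and strictly decreasing on $[0,1]$, with $q(1)=0$. The free energy $S(r)=r\log z+\log q$ is continuous on $[0,1]$, and $S'=\log z$ is strictly increasing. We let $\mu_0$ and $\mu_1$ be the empty and the full configuration.

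By~\cite{Geo}, a translation invariant probability measure $\bar\nu$ such that
\begin{equation}\label{e:canon}
\bar\nu[F(\eta^x)e^{-\nabla_xH}]=\bar\nu[F]\quad\text{for all $x$ and all local $F$}
\end{equation}
is a mixture $\int\mu_r\,\pi(dr)$. The flux is $G(r)=\mu_r[c_0s_0]$. In case (R) the Green--Kubo conductivity has the variational form~\cite{Spohn,VY}
\begin{equation}\label{e:sigma}
\sigma(r)=\inf_{f\ \mathrm{local}}\tfrac12\mu_r\big[c^0_0\,(s_0+(df)_0)^2\big],\qquad (df)_x=\sum_y\nabla_x\tau_yf .
\end{equation}

A \emph{form} is a family $\xi_x=\tau_x\xi_0$ with $\xi_0\in L^2(\mu_r)$. If $T$ is a finite sequence of exchanges, $\int_T\xi$ denotes the sum of the corresponding $\xi_x$, each evaluated just before its exchange. The form is \emph{closed} if, for every $T$, $\int_T\xi=0$ almost surely on $\{T\eta=\eta\}$. We use the structure theorem of Varadhan and Yau~\cite{VY}, whose mixing hypothesis always holds in one dimension:
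\begin{equation}\label{e:VY}
\text{if $0<r<1$ and $\xi$ is closed, then }\ \xi_0=a\,s_0+\lim_{n}(df_n)_0\ \text{ in }L^2(\mu_r),
\end{equation}
for some $a\in\mathbb R$ and some local functions $f_n$.

The height $h_t(x)$ is defined by $h_0(0)=0$, by $h_t(x)-h_t(x-1)=-\eta_x(t)$, and by the rule that $h(x)$ increases by $s_x$ at each exchange across the bond $x$. We consider arbitrary deterministic initial configurations, indexed by $L$, such that $L^{-1}h_0(\lfloor Lx\rfloor)\to u_0(x)$ for every $x$. For a continuous flux $\mathcal G$, extended by constants outside $[0,1]$, we denote by $u^{\mathcal G}$ the Lipschitz viscosity solution of
\[
\partial_tu=\mathcal G(-\partial_xu),\qquad u(0,\cdot)=u_0 .
\]
Every Lipschitz subsolution of such a problem lies below its solution~\cite{Ish}. If $\mathcal G$ is Lipschitz, $-\partial_xu^{\mathcal G}$ is the entropy solution of the conservation law with flux $\mathcal G$~\cite{KR}.

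We now introduce the tilted stationary equation. Let
\[
\cL^\theta f=\cL f+c_0(e^{\theta s_0}-1)f(\eta^0),\qquad W=e^{-\theta(\eta_1-\rho)} .
\]
A probability measure $\nu$ on $\{0,1\}^\Z$ is a \emph{tilted state} with parameters $(\theta,\rho,\lambda)$, $\theta\ne0$, if for all local $f$
\begin{subequations}
\begin{align}
\nu[\cL^\theta f]&=\lambda\,\nu[f],\label{e:eigen}\\
\nu[f]&=\nu[W\tau_1f].\label{e:shift}
\end{align}
\end{subequations}
Taking $f=1$ shows that $\lambda=\nu[c_0(e^{\theta s_0}-1)]$ and $\rho\in[0,1]$. If $\rho\in\{0,1\}$, then $\nu=\mu_\rho$ and $\lambda=0$.

\begin{prop}\label{p:reduce}
Let $\mathcal G\in C[0,1]$ and $\theta_0,\eps>0$. Suppose that every tilted state with $\theta=\pm\theta_0$ satisfies
\begin{equation}\label{e:goal}
\lambda\le\theta\,\mathcal G(\rho)+\eps|\theta| .
\end{equation}
Then $\limsup_N|j_N-\mathcal G(\rho)|\le\eps$ whenever the density on the ring tends to $\rho$. Moreover, for all $t>0$ and $x$,
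\[
\limsup_{L\to\infty}L^{-1}\log\bP\big(|L^{-1}h_{Lt}(\lfloor Lx\rfloor)-u^{\mathcal G}(t,x)|\ge2\eps t\big)\le-\theta_0\eps t .
\]
\end{prop}

\begin{proof}
Let $\theta=\pm\theta_0$. On the ring with $M$ particles, $\cL^\theta$ has a Perron eigenvalue $\lambda_N$ with a normalized left eigenvector $\nu_N$. The eigenvalue is the growth rate of $\bE e^{\theta h_t(0)}$, so $\lambda_N\ge\theta j_N$ by Jensen's inequality. A direct calculation at the bonds $0$ and $1$ shows that $\cL^\theta$ commutes with $f\mapsto e^{-\theta\eta_1}\tau_1f$. Hence $\nu_N[e^{-\theta\eta_1}\tau_1f]=Z\nu_N[f]$ for a constant $Z$, and $N$ iterations give $Z=e^{-\theta M/N}$. Every limit point of $\nu_N$ is therefore a tilted state. The first claim follows from~\eqref{e:goal} with both signs of $\theta$.

For the second claim, put $v_L(t,x)=L^{-1}\log\bE e^{\theta h_{Lt}(\lfloor Lx\rfloor)}$. These functions are uniformly Lipschitz up to $O(1/L)$. Let $v$ be a locally uniform limit along a subsequence, so that $v(0,\cdot)=\theta u_0$. Let $\varphi$ be smooth, and suppose that on a closed rectangle $U\subset\{t>0\}$ the function $v-\varphi$ attains its maximum only at an interior point $P$. Define probability measures by
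\[
\nu_L[f]\ \propto\sum_x\int 1_U(t/L,x/L)\,e^{-L\varphi(t/L,x/L)}\,\bE\big[e^{\theta h_t(x)}\tau_xf(\eta(t))\big]\,dt .
\]
The weight of $(t,x)$ is $e^{L(v_L-\varphi)}$. It concentrates at $P$, and the boundary of $U$ contributes an exponentially small fraction of the total. Furthermore,
\[
\frac d{dt}\bE\big[e^{\theta h_t(x)}\tau_xf\big]=\bE\big[e^{\theta h_t(x)}\tau_x\cL^\theta f\big],\qquad
e^{\theta h_t(x+1)}=e^{\theta h_t(x)}e^{-\theta\eta_{x+1}(t)} .
\]
Integrating by parts in $t$ and shifting the sum over $x$, we find that every limit point of $\nu_L$ is a tilted state with $\lambda=\partial_t\varphi(P)$ and $\rho=-\partial_x\varphi(P)/\theta$.

By~\eqref{e:goal}, $v$ is thus a viscosity subsolution of $\partial_tv=\theta\mathcal G(-\partial_xv/\theta)+\eps|\theta|$. For either sign of $\theta$, the solution of this equation is $\theta u^{\mathcal G}+\eps|\theta|t$. Hence $v\le\theta u^{\mathcal G}+\eps|\theta|t$, and Chebyshev's inequality completes the proof.
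\end{proof}

To study tilted states we need an entropy estimate. Let $p_B(\eta)=\nu(\eta_B)$ be the marginal on a finite interval $B$, and put
\[
g_B=\log p_B+H_B,\qquad \ell_x^B=\nabla_xg_B,\qquad \Theta(u)=e^u-1-u,\qquad \cK_x^B=\nu[\Theta(\ell_x^B)] .
\]
Let $f_x^n=g_{[-n,x]}-g_{[-n,x)}=\log\nu(\eta_x\,|\,\eta_{[-n,x)})+\tau_x\Phi$, and let $w=c_0(e^{\theta s_0}-1)-\lambda$.

\begin{lemma}\label{l:ent}
Let $\nu$ be a tilted state with $0<\rho<1$ and $|\theta|\le1$.
\begin{itemize}
\item[(a)] All $p_B$ are strictly positive.
\item[(b)] Let $y\ge1$ and $b>y+R$, and write $\ell_x=\ell_x^{(-n,b]}$ and $f=f^n_b$. Then, with $\delta_n\to0$ as $n\to\infty$,
\begin{equation}\label{e:balance}
\nu[c_y\Theta(\ell_y)]-\nu[c_0e^{\theta s_0}\nabla_0f]\le\nu[c_y^*-c_y]+\nu[wf]+\sum_{x=y+1}^b\nu[(1-W)c_x\ell_x]+\delta_n .
\end{equation}
The left hand side is a sum of two nonnegative terms.
\item[(c)] Fix $x$ and $b$, and let $|\theta|$ be small, depending on $x$ and $b$. For all $B\subset(-\infty,b]$ to which $x$ is interior, $\cK_x^B\le C|\theta|$ in case (G), and $\cK^B_x\le C\theta^2$ in case (R) with $\theta=\kappa E$. The constant $C$ depends only on the model and on $\kappa$.
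\end{itemize}
\end{lemma}

The proof is given in Appendix~\ref{s:app}. We record some elementary identities. Let $x$ be interior to $B$, and let $F$ depend only on the sites in $B$. A change of variables, together with $(1-e^{u/2})^2\le\Theta(u)$, gives
\begin{equation}\label{e:cv}
\nu[e^{\ell_x^B}F]=\nu[F(\eta^x)e^{-\nabla_xH}],\qquad \nu|1-e^{\ell_x^B}|\le C\sqrt{\cK_x^B},\qquad \nu|\ell_x^B|\le C\Big(\sqrt{\cK_x^B}+\cK_x^B\Big).
\end{equation}
In particular $e^{\ell_x^B}$ is a martingale in $B$, and $\cK_x^B$ increases with $B$. In case (R), if also $F(\eta^x)=-F(\eta)$, then
\begin{equation}\label{e:sym}
\nu[c^0_xF]=\tfrac12\nu\big[c_x^0(1-e^{\ell_x^B})F\big]=\nu\big[c_x^0(1-e^{\ell_x^B})_+F\big].
\end{equation}
If $0\in B$, then~\eqref{e:shift} implies
\begin{equation}\label{e:cov}
\tau_1g_B=g_{B+1}+\log W,\qquad \tau_1\ell_x^B=\ell_{x+1}^{B+1}-\theta\nabla_{x+1}\eta_1 .
\end{equation}
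Finally, $\nu[1/\nu(\eta_A|\eta_B)]=2^{|A|}$ for disjoint $A$ and $B$. Logarithms of conditional probabilities therefore have exponential tails.

Consider now a sequence of tilted states with $0<\rho<1$ and $\theta\to0$, as in Lemma~\ref{l:ent}(c). Along a subsequence, $\nu$ converges to a measure $\bar\nu$, and the densities converge to a limit that we again call $\rho$. By~\eqref{e:shift}, $\bar\nu$ is translation invariant with density $\rho$. By~\eqref{e:cv} it satisfies~\eqref{e:canon}. The zeroth order term is thus
\begin{equation}\label{e:zero}
\bar\nu=\int\mu_r\,\pi(dr),\qquad\int r\,\pi(dr)=\rho .
\end{equation}

\section{Linear Response Theory in Infinite Volume}\label{s:lin}

In this section we assume (R) and solve~\eqref{e:eigen}--\eqref{e:shift} to first order in the field.

\begin{prop}\label{p:weak}
For every $\eps>0$ there is $E_0>0$ such that the following holds for $0<E<E_0$. If the density on the ring tends to $\rho\in[0,1]$, then
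\[
\limsup_{N\to\infty}|j_N/E-\sigma(\rho)|\le\eps .
\]
On the infinite line, for all $t>0$ and $x$, the probability that
$|L^{-1}h_{Lt/E}(\lfloor Lx\rfloor)-u^\sigma(t,x)|\ge2\eps t$
tends to zero exponentially fast as $L\to\infty$.
\end{prop}

\begin{remark}
Negative fields are covered by reflection. No assumption is made on the shape of $\sigma$. Taking $u_0(x)=-\rho x$ shows that Einstein's relation also holds for the long time current on $\Z$, starting from any configuration of asymptotic density $\rho$.
\end{remark}

The proof uses a family of local functions which measure the pressure. Fix $m\ge1$, and put
\[
\Psi_y(\eta)=1\{\eta_y=\dots=\eta_{y+m-1}=0\}\;e^{H(\eta)-H(\hat\eta)} ,
\]
where $\hat\eta$ is obtained by deleting these $m$ sites and closing the gap. The energy difference is a local function. By~\eqref{e:gibbs},
\begin{equation}\label{e:widom}
\mu_r[F\Psi_y]=q^m\mu_r[F]\quad\text{if $F$ depends only on sites to the left of $y$.}
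\end{equation}
On configurations that vanish on $[y,y+m]$ the two possible deletions agree. Hence $\Psi_{y+1}-\Psi_y=\eta_y\Psi_{y+1}-\eta_{y+m}\Psi_y$. Let $T$ be the sequence of exchanges at $y,\dots,y+m-1$. It maps the support of the first term onto the support of the second, and leaves $\hat\eta$ unchanged. Consequently, for local $F$ and large $B$,
\begin{align}
\mu_r[\eta_y\Psi_{y+1}(F\circ T-F)]&=\mu_r[(\Psi_y-\Psi_{y+1})F],\label{e:T1}\\
\nu[\Psi_{y+1}-\Psi_y]&=\nu\big[\eta_y\Psi_{y+1}(1-e^{g_B\circ T-g_B})\big].\label{e:T2}
\end{align}

\begin{lemma}\label{l:period}
Let $\Pi_m(\xi)=\mu_r[\eta_y\Psi_{y+1}\int_T\xi]$. If $\xi$ is as in~\eqref{e:VY}, then $\Pi_m(\xi)=a\,m\,r\,q^m$. Furthermore, $\sigma$ is continuous on $[0,1]$, and $\sigma\ge c_*rq$ for some $c_*>0$.
\end{lemma}

The last two facts are known~\cite{SY,VY}. We include the short argument.

\begin{proof}
The functional $\Pi_m$ is continuous on $L^2(\mu_r)$, and $\Pi_m(s)=mrq^m$ by~\eqref{e:widom}. By~\eqref{e:T1}, $\Pi_m(df)=\sum_x\mu_r[(\Psi_y-\Psi_{y+1})\tau_xf]$. This sum telescopes, and it vanishes by mixing. The first claim follows.

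For $m=1$ and $\xi=s+df$, the Cauchy--Schwarz inequality gives $rq=\Pi_1(\xi)\le C(rq)^{1/2}\|\xi_0\|$. This is the lower bound on $\sigma$.

As an infimum of continuous functions, $\sigma$ is upper semicontinuous. It is nonnegative and vanishes at $0$ and $1$. Let $r_j\to r\in(0,1)$, and let $\xi^j=s+df_j$ be within $1/j$ of the infimum in~\eqref{e:sigma} at $r_j$. Along a subsequence $\mu_{r_j}[F\xi^j_0]\to\mu_r[F\xi_0]$ for all local $F$, with $\frac12\mu_r[c_0^0\xi_0^2]\le\liminf\sigma(r_j)$. Closedness and the value of $\Pi_1$ are expressed by such local averages, so they pass to the limit. Thus $\xi$ is closed with $a=1$, and $\sigma(r)\le\liminf\sigma(r_j)$.
\end{proof}

\noindent{\it Proof of Prop.~\ref{p:weak}.}
Fix $\kappa\ne0$. Consider a sequence of tilted states with $E\to0$ and $\theta=\kappa E$ for which~\eqref{e:zero} holds. We will show that
\begin{equation}\label{e:main1}
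\limsup\frac{\lambda}{E^2}\le\max_{0\le r\le1}\Big\{\kappa\sigma(r)-c_*\kappa^2(r-\rho)\big(q(\rho)-q(r)\big)\Big\}.
\end{equation}
Since $\sigma$ and $q$ are continuous and $q$ is strictly decreasing, the right hand side is at most $\kappa\sigma(\rho)+\eps|\kappa|/2$ for all $\rho$, once $|\kappa|$ is large. Fix such a value of $|\kappa|$. By compactness, for all small $E$, \eqref{e:goal} holds with $\theta_0=|\kappa|E$, with $\mathcal G=E\sigma$, and with $\eps E$ in place of $\eps$. Proposition~\ref{p:reduce} then gives the result.

We first construct the first order term. For local $F$, the quantity $\nu[F(1-e^{\ell_x^B})]$ does not depend on the large interval $B$, and its square is at most $\cK_x^B\,\nu[F^2(1+e^{\ell_x^B/2})^2]$. By Lemma~\ref{l:ent}(c) and the Riesz theorem there are $\omega_x\in L^2(\bar\nu)$ such that, along a subsequence,
\[
E^{-1}\nu\big[F(1-e^{\ell_x^B})\big]\to\bar\nu[F\omega_x]\quad\text{for all $x$ and all local $F$.}
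\]
Telescoping along any sequence $T$ of exchanges, and changing variables in each term, we obtain
\begin{equation}\label{e:path}
E^{-1}\nu\big[F(1-e^{g_B\circ T-g_B})\big]\to\bar\nu\Big[F\int_T\omega\Big].
\end{equation}
In particular $\int_T\omega=0$ almost surely on $\{T\eta=\eta\}$. By~\eqref{e:shift} and~\eqref{e:cov}, $\tau_1\omega_x=\omega_{x+1}+\kappa\nabla_{x+1}\eta_1$. Now $\nabla_0\eta_1=s_0$ and $\nabla_1\eta_1=-s_1$, so the family
\[
\xi_x=s_x+\omega_x+\kappa s_01_{\{x=0\}}
\]
satisfies $\xi_x=\tau_x\xi_0$. Along a closed path the net number of particles crossing any bond is zero. Hence $\xi$ is a closed form for $\mu_r$, for $\pi$-almost every $r$.

Next we expand~\eqref{e:eigen}, using~\eqref{e:sym}. For $f=1$ we get
\begin{equation}\label{e:lam}
\frac{\lambda}{E^2}\to\frac\kappa2\,\bar\nu\big[c_0^0s_0(\omega_0+(1+\kappa)s_0)\big]=\frac\kappa2\,\bar\nu[c_0^0s_0\xi_0].
\end{equation}
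For a general local $f$,
\[
E^{-1}\nu[c_x\nabla_xf]\to\tfrac12\bar\nu[c_x^0(\omega_x+s_x)\nabla_xf],\qquad
E^{-1}\nu[c_0(e^{\theta s_0}-1)f(\eta^0)]\to\tfrac\kappa2\bar\nu[c_0^0s_0\nabla_0f].
\]
The first order equation is therefore
\begin{equation}\label{e:poisson}
\sum_x\bar\nu[c_x^0\,\xi_x\nabla_xf]=0\quad\text{for all local $f$.}
\end{equation}
This is the weak form of the Poisson equation for the equilibrium generator.

To separate the densities, replace $f$ by $f\,\psi(N_B/|B|)$ with $\psi\in C^1$, and let $B\uparrow\Z$. The gradient of the second factor is $O(1/|B|)$ and lives on two bonds. It follows that, for $\pi$-almost every $r$, $\mu_r[c_0^0\xi_0(df)_0]=0$ for all local $f$. By~\eqref{e:VY}, $\xi_0$ is then $a(r)$ times the projection of $s_0$ onto the orthogonal complement of the $(df)_0$ in $L^2(c_0^0\mu_r)$. Thus
\[
\tfrac12\mu_r[c^0_0s_0\xi_0]=a(r)\sigma(r),\qquad \frac{\lambda}{E^2}\to\kappa\int a\sigma\,d\pi .
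\]
At $r=0,1$ we have $\xi=0$ and we set $a=1$. Note that $a\sigma$, and hence $arq$, is $\pi$-integrable.

It remains to find the conditions satisfied by $a$ and $\pi$. We compute the limit of $E^{-1}\nu[\Psi_3-\Psi_2]$ in two ways. By~\eqref{e:T2}, \eqref{e:path} and Lemma~\ref{l:period} it equals $\int(a-1)mrq^m\,d\pi$. By~\eqref{e:shift} we have $\nu[\Psi_3-\Psi_2]=\nu[(1-W)\Psi_3]$, so by~\eqref{e:widom} the limit also equals $\kappa\int(r-\rho)q^m\,d\pi$. Together with~\eqref{e:zero}, this gives the solvability conditions
\begin{equation}\label{e:solv}
\int(a-1)\,r\,q\,P'(q)\,d\pi=\kappa\int(r-\rho)P(q)\,d\pi
\end{equation}
for all polynomials $P$, and by approximation for all $P\in C^1$.

If $P'\ge0$, then $P(q(r))$ is nonincreasing in $r$, so $\int(r-\rho)P(q)\,d\pi\le0$. Since $q$ is one-to-one, we deduce that $\kappa(a-1)\le0$ $\pi$-almost everywhere. Using $\sigma\ge c_*rq$, and then~\eqref{e:solv} with $P(q)=q$, we obtain
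\[
\kappa\int(a-1)\sigma\,d\pi\le c_*\kappa\int(a-1)rq\,d\pi=-c_*\kappa^2\int(r-\rho)\big(q(\rho)-q(r)\big)\,d\pi .
\]
This proves~\eqref{e:main1}. \qed

\section{The Euler Limit at a Fixed Field}\label{s:euler}

We now assume (G). The rates are fixed, and $\theta$ is the only small parameter.

\begin{prop}\label{p:euler}
Assume (G), and suppose that $G$ is concave or convex on $[0,1]$. Then, for all $t>0$, $x\in\mathbb R$ and $\delta>0$, the probability that
\[
|L^{-1}h_{Lt}(\lfloor Lx\rfloor)-u^G(t,x)|\ge\delta
\]
tends to zero exponentially fast as $L\to\infty$. In particular, the empirical density converges weakly, in probability, to the entropy solution of~\eqref{e:euler}.
\end{prop}

\begin{remark}
As an example, take $H=0$ and $c_x=\big(1+\alpha(\eta_{x-1}+\eta_{x+2})\big)e^{Es_x/2}$, with any $E>0$. Condition (G) holds with
\[
k=-2\sinh(E/2)\big(\eta_0+\alpha(\eta_{-1}\eta_0+\eta_0\eta_1-\eta_{-1}\eta_1)\big).
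\]
The flux $G(r)=2\sinh(E/2)\,r(1-r)(1+2\alpha r)$ is concave for $-\frac14\le\alpha\le\frac12$. The model is not attractive when $\alpha\neq0$. For $\alpha>0$ an extra particle at $2$ speeds up the departure from $0$, and for $\alpha<0$ an extra particle at $-1$ slows down the arrival at $1$.
\end{remark}

We need two consequences of (G). Summing the identity $\mu_r[c_x\nabla_xF]=\mu_r[(c_x^*-c_x)F]$ over $x$ shows that $\mu_r[\cL F]=0$ for local $F$. Using the same identity with $x=0$ and $F=\sum_{|y|\le n}y\eta_y$, and letting $n\to\infty$, gives
\[
G=-\sum_y\Cov_{\mu_r}(k,\eta_y)=-\frac{d\bar k}{d\log z},\qquad\text{where }\bar k(r)=\mu_r[k].
\]
Hence $Q=GS'+\bar k$ satisfies $Q'=G'S'$, which makes it the flux associated with $S$. It is continuous on $[0,1]$, because $|G|\le Cr(1-r)$ and $S'$ grows only logarithmically at the endpoints.

Consider a sequence of tilted states with $\theta\to0$ for which~\eqref{e:zero} holds. Under $\bar\nu$, the density $r$ is a function of the sites to the left of any $x$. Write $\sv_x$ for the factor $\sv$ of~\eqref{e:gibbs}, evaluated on $(x-R,x]$. Then
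\begin{equation}\label{e:fstar}
f_x^*:=\log\bar\nu(\eta_x\,|\,\eta_{(-\infty,x)})+\tau_x\Phi=\eta_x\log z+\log q+\log\sv_x-\log\sv_{x-1}
\end{equation}
for $0<r<1$, and $\mu_r[f^*_x]=S(r)$ for all $r\in[0,1]$. The next lemma says that the distant sites carry no further information, however many of them are observed.

\begin{lemma}\label{l:memory}
Let $x\ge1$, let $F$ be local, and let $n\to\infty$ in any way along the sequence. Then $\nu[Ff_x^n]\to\bar\nu[Ff_x^*]$.
\end{lemma}

\begin{proof}
Let $\Ent$ denote Shannon entropy under $\nu$, and put $\mathsf h_x=\inf_n\Ent(\eta_x\,|\,\eta_{[-n,x)})$. By~\eqref{e:shift} and~\eqref{e:cov}, $\mathsf h_{x+1}=\mathsf h_x+O(\theta)$.

Fix $A=[x,x+M)$. Let $\Sigma$ record $N_A$ and the $R$ occupations at each end of $A$. Any two configurations on $A$ with the same $\Sigma$ are connected by exchanges at bonds interior to $A$. Apply~\eqref{e:cv} and Lemma~\ref{l:ent}(c) to these bonds, with $B=[-n,x+M)$. They show that the law of $\eta_A$, given $\Sigma$ and $\eta_{[-n,x)}$, is within $o(1)$ of the law proportional to $e^{-H_A}$, in mean total variation and uniformly in $n$. The latter law depends only on $\Sigma$. Therefore
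\[
\Ent(\eta_A\,|\,\eta_{[-n,x)})\ge\Ent(\eta_A\,|\,\Sigma)-o(1)\ge\Ent(\eta_A)-\log\big(4^R(M+1)\big)-o(1),
\]
uniformly in $n$. By the chain rule, the infimum over $n$ of the left hand side is $M\mathsf h_x+o(1)$. As $M$ is arbitrary, $\liminf\mathsf h_x$ is at least the entropy per site of $\bar\nu$.

Now let
\[
X_m=\log\frac{\nu(\eta_x\,|\,\eta_{[-n,x)})}{\nu(\eta_x\,|\,\eta_{[x-m,x)})} .
\]
Then $0\le\nu[X_m]\le\Ent(\eta_x\,|\,\eta_{[x-m,x)})-\mathsf h_x$, and so $\lim_m\limsup\nu[X_m]=0$. By Pinsker's inequality, $\nu|X_m|\le\nu[X_m]+\sqrt{2\nu[X_m]}$. We may therefore condition on $m$ sites only. For fixed $m$ we pass to the limit by weak convergence, and we then let $m\to\infty$ by martingale convergence.
\end{proof}

\noindent{\it Proof of Prop.~\ref{p:euler}.}
Along the sequence, $\lambda/\theta\to\bar G:=\int G\,d\pi$. We may assume that $\theta$ has a constant sign $\varsigma$. By compactness and Proposition~\ref{p:reduce}, it suffices to prove that
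\begin{equation}\label{e:main2}
\varsigma\,\big(\bar G-G(\rho)\big)\le0 .
\end{equation}

Fix $y$ and $b$ as in Lemma~\ref{l:ent}(b). For each tilted state choose $n\ge1/|\theta|$ so large that $\delta_n\le\theta^2$. We compute the right hand side of~\eqref{e:balance} to first order in $\theta$. By (G) and~\eqref{e:shift},
\[
\theta^{-1}\nu[c_y^*-c_y]=\theta^{-1}\nu[(W-1)\tau_{y+1}k]\to-\bar\nu[(\eta_1-\rho)\tau_{y+1}k].
\]
By Lemma~\ref{l:memory},
\[
\theta^{-1}\nu[wf]\to\bar\nu[(c_0s_0-\bar G)f_b^*].
\]

For the sum, let $y<x\le b$ and $b'=b+2R$. Write $\ell_x=\ell_x'-\nabla_x\psi$, where
\[
\ell'_x=\ell_x^{(-n,b']},\qquad\psi=f^{n-1}_{b+1}+\dots+f^{n-1}_{b'} .
\]
By Lemma~\ref{l:ent}(c), $\nu[\Theta(\ell_x')]\to0$, and so $\nu|\ell'_x|\to0$. Let $F$ be a local function of the sites in $(-n,b']$. By~\eqref{e:cv},
\[
\nu[F\,\psi(\eta^x)]=\nu\big[e^{\ell_x'}F(\eta^x)e^{-\nabla_xH}\psi\big].
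\]
We claim that the factor $e^{\ell_x'}$ can be dropped. Young's inequality reads $(e^u-1)v\le e^u\Theta(-u)+\Theta(v)$. We use it with $u=\ell_x'$ and $v=\pm\beta\psi$, where $\beta>0$ is small. By~\eqref{e:cv} and the exponential tails of $\psi$,
\[
\nu\big[|e^{\ell_x'}-1|\,|\psi|\big]\le C\beta^{-1}\nu[\Theta(\ell'_x)]+C\beta ,
\]
which proves the claim. Lemma~\ref{l:memory} and~\eqref{e:canon} now give $\nu[F\ell_x]\to-\bar\nu[F\nabla_x\psi^*]$, where $\psi^*=f^*_{b+1}+\dots+f^*_{b'}$. By~\eqref{e:fstar},
\[
-\nabla_x\psi^*=\nabla_x\log\sv_b-1_{\{x=b\}}s_b\log z ,
\]
with the value $0$ when $r\in\{0,1\}$. Since $(1-W)/\theta\to\eta_1-\rho$ uniformly, we conclude that
\[
\theta^{-1}\sum_{x=y+1}^b\nu[(1-W)c_x\ell_x]\to\bar\nu\big[(\eta_1-\rho)(\cL\log\sv_b-c_bs_b\log z)\big].
\]

We now let $b\to\infty$ and then $y\to\infty$. Each $\mu_r$ is mixing, and the functions involved are integrable under $\bar\nu$, so dominated convergence applies. The three limits become $-\Cov_\pi(r,\bar k)$, $\Cov_\pi(G,S)$ and $-\Cov_\pi(r,GS')$. In the last one we used $\mu_r[\cL\log\sv_b]=0$. The left hand side of~\eqref{e:balance} is nonnegative, and hence
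\begin{equation}\label{e:tartar}
\varsigma\,\big(\Cov_\pi(r,Q)-\Cov_\pi(G,S)\big)\le0 .
\end{equation}
Because $Q'=G'S'$, the difference of covariances equals $\frac12\iint\mathcal B(r,r')\,\pi(dr)\pi(dr')$, where
\[
\mathcal B(r,r')=\frac12\int_r^{r'}\!\!\int_r^{r'}\big(G'(u)-G'(v)\big)\big(S'(u)-S'(v)\big)\,du\,dv .
\]

If $\varsigma G$ is concave, \eqref{e:main2} is Jensen's inequality. Otherwise $\varsigma G$ is convex. Since $S'$ is strictly increasing, $\varsigma\mathcal B(r,r')\ge0$, with equality only if $G$ is affine between $r$ and $r'$. By~\eqref{e:tartar}, $G$ is affine on the convex hull of the support of $\pi$. Thus $\bar G=G(\rho)$, and~\eqref{e:main2} holds in this case too. \qed

\section{Conclusions}\label{s:concl}

We have reduced the large scale behavior of a one-dimensional driven lattice gas to an eigenvalue bound for a tilted stationary equation, and we have obtained this bound by first order perturbation theory. For weak fields, the Poisson equation and its solvability conditions give Einstein's relation in infinite volume. For fixed fields and Gibbsian steady states, the entropy balance gives the Euler limit through shocks.

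The method relies on the height function, so it is restricted to one dimension and one conserved quantity. We have also assumed nearest neighbor exchanges with strictly positive rates. At a fixed field we do not treat fluxes that are neither concave nor convex, since a single entropy does not then select a solution. When the steady states are not Gibbsian, we identify the flux only up to $o(E)$. Higher order corrections to Einstein's relation, as computed in~\cite{LPK} for one particle, would require a quantitative version of~\eqref{e:VY}.

\appendix
\section{The Entropy Estimate}\label{s:app}

This appendix contains the proof of Lemma~\ref{l:ent}.

\subsection{Positivity of the marginals}

Let $A$ be the event that there are finitely many particles. It is translation invariant, so iterating~\eqref{e:shift} gives $\nu(A)=\nu[W_x1_A]$ for all $x\in\Z$. On $A$, the weight $W_x$ equals $e^{\theta\rho x}$ up to a factor that is bounded above and below in $x$. It diverges in one direction, so $\nu(A)=0$ by Fatou's lemma. In the same way there are almost surely infinitely many holes.

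Testing~\eqref{e:eigen} with the indicator function of a cylinder gives
\begin{equation}\label{e:lower}
p_B(\eta^x)\ge\frac{p_B(\eta)}{C|B|}\qquad\text{if }x,x+1\in B .
\end{equation}
Any given pattern can be produced by exchanges from a configuration of positive probability on a larger interval. This proves (a).

\subsection{The balance of conditional entropy}

Let $B\subset B'$ be finite sets, and let $A$ be disjoint from $B'$ and from $\{x,x+1\}$. Suppose that $(\eta^x)_B$ and a bounded function $\gamma\ge0$ are determined by $\eta_{B'}$. Conditioning on $\eta_{B'}$ and using the positivity of relative entropy, we get
\begin{equation}\label{e:KL}
\nu\big[\gamma\,\nabla_x\log\nu(\eta_A|\eta_B)\big]\le\|\gamma\|_\infty\,I(\eta_A;\eta_{B'}\,|\,\eta_B),
\end{equation}
where $I$ is the conditional mutual information. If $B'=B$, the left hand side equals $-\nu[\gamma\mathcal D_x]$, where $\mathcal D_x\ge0$ is the relative entropy of $\nu(\cdot\,|\eta_B)$ with respect to $\nu(\cdot\,|(\eta^x)_B)$.

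Put $\tilde c_0=c_0e^{\theta s_0}$, and $\tilde c_x=c_x$ for $x\ne0$. For $f=f_b^n$, equation~\eqref{e:eigen} reads
\[
\sum_x\nu[\tilde c_x\nabla_xf]+\nu[wf]=0 .
\]
For $x<y$ we have $\nabla_xf=\nabla_x\log\nu(\eta_b|\eta_{[-n,b)})$. By~\eqref{e:KL}, those of these bonds that are interior to $[-n,b)$ give nonpositive terms. Among them we keep only $x=0$. The $R+1$ bonds at the left end contribute at most
\[
C\big(\Ent(\eta_b|\eta_{[-n,b)})-\Ent(\eta_b|\eta_{[-n-R-1,b)})\big).
\]
This tends to zero, because the entropies form a bounded monotone sequence in $n$. Hence
\[
-\nu[\tilde c_0\nabla_0f]\le\nu[wf]+\sum_{x=y}^{b}\nu[c_x\nabla_xg_{[-n,b]}]-\sum_{x=y}^{b-1}\nu[c_x\nabla_xg_{[-n,b)}]+o(1).
\]

By~\eqref{e:shift} and~\eqref{e:cov}, the second sum equals $\sum_{x=y+1}^b\nu[Wc_x\ell_x]$. In the first sum,
\[
\nabla_xg_{[-n,b]}=\ell_x+\nabla_x\log\nu(\eta_{-n}|\eta_{(-n,b]}).
\]
We apply~\eqref{e:KL} with $A=\{-n\}$ and $B'=(-n,b+R]$. By the symmetry of mutual information, each of the extra terms is at most
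\[
C\big(\Ent(\eta_{(b,b+R]}|\eta_{(-n,b]})-\Ent(\eta_{(b,b+R]}|\eta_{[-n,b]})\big),
\]
which also tends to zero. Finally, \eqref{e:cv} gives $\nu[c_y\ell_y]=\nu[c_y^*-c_y]-\nu[c_y\Theta(\ell_y)]$. This proves (b).

\subsection{Bounds on the entropy production}

Take $y=1$ and $b>R+1$, and let $|\theta|b^2$ be small. Put $K_n=\cK_1^{(-n,b]}$ and $K=K_{n+b}$. For $2\le x\le b$, let $\ell_x'=\ell_x^{(-n,b_x]}$, where $b_x=\max(b,x+R)$. By~\eqref{e:cov} and monotonicity in $B$, we have $\nu[\Theta(\ell'_x)]\le CK$.

For all but $R$ of these bonds, $\ell_x=\ell_x'$. For the others,
\[
-\ell_x\le|\ell_x'|-\log\nu(\eta_{(b,b_x]}\,|\,\eta_{(-n,b]})+C,\qquad \nu[e^{\ell_x}]\le C .
\]
The second bound holds because an exchange either permutes the configurations on $(-n,b]$ or changes only the site $b$. Thus $|\ell_x|\le|\ell'_x|+Y_x$, with $\nu[Y_x^2]\le C$. By~\eqref{e:cv},
\begin{equation}\label{e:suml}
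\sum_{x=2}^b\nu|\ell_x|\le C(1+b^2K).
\end{equation}

In case (G), both $\nu[c_1^*-c_1]$ and $\nu[wf]$ are $O(\theta)$. Hence~\eqref{e:balance} gives
\begin{equation}\label{e:KG}
K_n\le C|\theta|(1+b^2K)+C\delta_n .
\end{equation}

In case (R) we improve each of the three terms. First, $c_1^*-c_1=-2\sinh(E/2)c_1^0s_1$. By~\eqref{e:sym} and~\eqref{e:cv}, its mean is at most $C|\theta|\sqrt K$ in absolute value.

Second, replacing $c_x$ by $c_x^0$ in the sum costs $C\theta^2(1+b^2K)$, by~\eqref{e:suml}. For $x\ge2$ the function $(1-W)\ell_x$ changes sign under the exchange at $x$, so~\eqref{e:sym} yields
\[
\big|\nu[(1-W)c^0_x\ell_x]\big|\le C|\theta|\,\nu\big[(1-e^{\ell'_x})_+|\ell_x|\big].
\]
Both $(1-e^u)_+|u|$ and $(1-e^u)_+^2$ are bounded by $C\Theta(u)$. The sum over $x$ is therefore at most $C|\theta|(bK+\sqrt K)$.

Third, let $\bar f$ be the conditional mean of $f$ given $\eta_{[-n,b)}$. It is bounded, and $\nu[wf]=\nu[w\bar f]$. The function $u\mapsto u^2\log u^2$ is Lipschitz on $[0,1]$, and relative entropy dominates the squared Hellinger distance. Hence $|\nabla_0\bar f|\le C\sqrt{\mathcal D_0}$, with $\mathcal D_0$ defined as after~\eqref{e:KL}, for $A=\{b\}$ and $B=[-n,b)$. By~\eqref{e:cov} and~\eqref{e:cv}, $\nu|1-e^{\ell_0^B}|\le C(\sqrt K+|\theta|)$. Also, by~\eqref{e:cv},
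\[
\nu[c_0^0s_0\bar f]=\tfrac12\nu\big[c_0^0s_0\big(\bar f-e^{\ell_0^B}\bar f(\eta^0)\big)\big].
\]
The same identity with $1$ in place of $\bar f$ gives $|\lambda|\le C|\theta|(\sqrt K+|\theta|)$. Since $w=\theta c_0^0s_0-\lambda+O(\theta^2)$, we find
\[
\nu[wf]\le C|\theta|\Big(|\theta|+\sqrt K+\sqrt{\nu[\mathcal D_0]}\Big).
\]
The left hand side of~\eqref{e:balance} contains $\nu[\tilde c_0\mathcal D_0]$, which absorbs the last term at the cost of $C\theta^2$. Altogether,
\begin{equation}\label{e:KR}
K_n\le C|\theta|\big(|\theta|+\sqrt K+b^2K\big)+C\delta_n .
\end{equation}

The sequence $K_n$ is increasing, and it is $O(\log n)$ by~\eqref{e:lower}. Hence $K_{n+b}-K_n\to0$ along a subsequence. Along this subsequence, \eqref{e:KG} and~\eqref{e:KR} give $\sup_nK_n\le C|\theta|$ and $\sup_nK_n\le C\theta^2$, respectively. This is (c) for the bond $x=1$.

For any other bond we enlarge $B$ and apply~\eqref{e:cov} $|x-1|$ times. For small $|\theta|$ the accumulated weight lies between $\frac12$ and $2$, and $\ell_x^B$ changes by at most $|\theta|$. Since $\Theta(u+v)\le C\Theta(u)+Cv^2$ for $|v|\le1$, the same bounds hold. \qed

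\begin{thebibliography}{99}

\bibitem{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar, and E.~Saada. Euler hydrodynamics of one-dimensional attractive particle systems. {\em Ann. Probab.}, 34:1339--1369, 2006.

\bibitem{BFG} L.~Bertini, A.~Faggionato, and D.~Gabrielli. Large deviation principles for nongradient weakly asymmetric stochastic lattice gases. {\em Ann. Appl. Probab.}, 23:1--65, 2013.

\bibitem{BX} A.~Bou-Rabee and R.~Xu. Quantitative Einstein relation for reversible diffusions in a random environment. arXiv:2605.26082, 2026.

\bibitem{DOW} C.~De Lellis, F.~Otto, and M.~Westdickenberg. Minimal entropy conditions for Burgers equation. {\em Quart. Appl. Math.}, 62:687--700, 2004.

\bibitem{EI} L.~C. Evans and H.~Ishii. A PDE approach to some asymptotic problems concerning random differential equations with small noise intensities. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 2:1--20, 1985.

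\bibitem{EKKM} M.~R. Evans, Y.~Kafri, H.~M. Koduvely, and D.~Mukamel. Phase separation in one-dimensional driven diffusive systems. {\em Phys. Rev. Lett.}, 80:425--429, 1998.

\bibitem{Fritz} J.~Fritz. Entropy pairs and compensated compactness for weakly asymmetric systems. {\em Adv. Stud. Pure Math.}, 39:143--171, 2004.

\bibitem{FT} J.~Fritz and B.~T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. {\em Comm. Math. Phys.}, 249:1--27, 2004.

\bibitem{GMP} N.~Gantert, P.~Mathieu, and A.~Piatnitski. Einstein relation for reversible diffusions in a random environment. {\em Comm. Pure Appl. Math.}, 65:187--228, 2012.

\bibitem{Geo} H.-O. Georgii. {\em Canonical Gibbs Measures}. Lecture Notes in Mathematics 760. Springer, 1979.

\bibitem{Hol} R.~Holley. Free energy in a Markovian model of a lattice spin system. {\em Comm. Math. Phys.}, 23:87--99, 1971.

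\bibitem{Ish} H.~Ishii. Uniqueness of unbounded viscosity solution of Hamilton--Jacobi equations. {\em Indiana Univ. Math. J.}, 33:721--748, 1984.

\bibitem{KR} K.~H. Karlsen and N.~H. Risebro. A note on front tracking and the equivalence between viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws. {\em Nonlinear Anal.}, 50:455--469, 2002.

\bibitem{KLS} S.~Katz, J.~L. Lebowitz, and H.~Spohn. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. {\em J. Stat. Phys.}, 34:497--537, 1984.

\bibitem{KL} C.~Kipnis and C.~Landim. {\em Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{LPK} J.~C. Latorre, G.~A. Pavliotis, and P.~R. Kramer. Corrections to Einstein's relation for Brownian motion in a tilted periodic potential. arXiv:1208.2150, 2012.

\bibitem{LR} J.~L. Lebowitz and H.~Rost. The Einstein relation for the displacement of a test particle in a random environment. {\em Stochastic Process. Appl.}, 54:183--196, 1994.

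\bibitem{Lou} M.~Loulakis. Einstein relation for a tagged particle in simple exclusion processes. {\em Comm. Math. Phys.}, 229:347--367, 2002.

\bibitem{Nag} Y.~Nagahata. The gradient condition for one-dimensional symmetric exclusion processes. {\em J. Stat. Phys.}, 91:587--602, 1998.

\bibitem{Pan} E.~Yu. Panov. Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. {\em Math. Notes}, 55:517--525, 1994.

\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. {\em Comm. Math. Phys.}, 140:417--448, 1991.

\bibitem{Sep} T.~Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. {\em Ann. Probab.}, 27:361--415, 1999.

\bibitem{Spohn} H.~Spohn. {\em Large Scale Dynamics of Interacting Particles}. Springer, 1991.

\bibitem{SY} H.~Spohn and H.-T. Yau. Bulk diffusivity of lattice gases close to criticality. {\em J. Stat. Phys.}, 79:231--241, 1995.

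\bibitem{VY} S.~R.~S. Varadhan and H.-T. Yau. Diffusive limit of lattice gas with mixing conditions. {\em Asian J. Math.}, 1:623--678, 1997.

\bibitem{Wid} B.~Widom. Some topics in the theory of fluids. {\em J. Chem. Phys.}, 39:2808--2812, 1963.

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. {\em Lett. Math. Phys.}, 22:63--80, 1991.

\end{thebibliography}
\end{document}
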